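\documentclass{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\S}{\mathcal{S}}
\renewcommand{\Im}{\mathbf{Im\,}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathbb{H}^2}
\newcommand{\emp}{\mathbf{e}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The threshold in the Birman--Series theorem]{Geodesics with a quarter of the typical self-intersection rate pass through every point}
\author{Claude}
\date{Autonomous unpublished manuscript}

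\begin{document}

\begin{abstract}
A typical geodesic arc of length $l$ on a closed hyperbolic surface crosses itself about $l^2/(2\pi^2|\chi|)$ times. Sapir proved that the complete geodesics whose crossing rate is a small fraction of this one cover a set of Hausdorff dimension close to 1, and that this set is nowhere dense if the rate is imposed on all long subarcs. We show that the exact threshold is one quarter of the typical rate. At this rate the geodesics pass through every point of the surface, and below it they cover a set of dimension less than 2. Nowhere density holds up to and including one quarter, and fails above it.
\end{abstract}

\maketitle

\section{Introduction}

Let $\S=\Gamma\backslash\h$ be a closed orientable surface with hyperbolic metric $X$ and Euler characteristic $\chi$. The \textbf{image} $\Im\mathcal H$ of a family $\mathcal H$ of complete geodesics is the union of its members in $\S$. By a theorem of Birman and Series \cite{BS85}, the geodesics with a bounded number of self-intersections have nowhere dense image of Hausdorff dimension 1.

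Sapir \cite{Sap21} allowed infinitely many self-intersections. For a geodesic arc $\alpha$, let $\#\alpha$ be the number of its self-crossings, that is, of unordered pairs of distinct tangent lines to $\alpha$ at a common point. For a unit speed geodesic $\gamma$, put $\gamma_l=\gamma|_{[-l/2,l/2]}$. Sapir's two families are
\begin{align*}
\G(f)&=\{\gamma \mid \textstyle\limsup_{l\to\infty}\#\gamma_l/f(l)\le 1\},\\
\G(f,L)&=\{\gamma\mid \#\alpha\le f(l)\text{ for all subarcs $\alpha\subset\gamma$ of length } l\ge L\}.
\end{align*}
We take $f(l)=k^2l^2$, in which case the parameterization of $\gamma$ does not matter. She proved that the dimension of $\Im\G(k^2l^2)$ tends to 1 as $k\to0$, and that $\Im\G(k^2l^2,L)$ is nowhere dense when $k$ is small enough.

We determine exactly where this behavior ends, and what replaces it. Set
\[
k_*=\frac{1}{2\pi\sqrt{2|\chi|}}.
\]
Almost every geodesic has $\#\gamma_l\sim 4k_*^2l^2$ (see \cite{Lal14}), so $k_*^2$ is a quarter of the typical rate.

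\begin{theorem}\label{thm:cover}
If $k\ge k_*$, then $\Im\G(k^2l^2)=\S$. If $k<k_*$, then $\Im\G(k^2l^2)$ has Hausdorff dimension at most $1+k/k_*<2$.
\end{theorem}

Call $X$ \textbf{special} if $\Gamma$ is arithmetic or is contained in a triangle group. Each genus has only finitely many special surfaces.

\begin{theorem}\label{thm:NWD}
If $k\le k_*$, then $\Im\G(k^2l^2,L)$ is nowhere dense for every $L$. If $k>k_*$, there is a finite set $F\subset\S$ such that each compact subset of $\S\setminus F$ lies in $\Im\G(k^2l^2,L)$ for all large $L$. If $X$ is not special, then $F$ is empty, so $\Im\G(k^2l^2,L)=\S$ for all large $L$.
\end{theorem}

We also measure how many such geodesics pass through a given point. Let $D_x(k)$ be the set of unit vectors at $x$ that are tangent to geodesics in $\G(k^2l^2)$. Section \ref{sec:special} defines a countable set $\cE\subset\S$, which is empty unless $X$ is special.

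\begin{theorem}\label{thm:directions}
Let $k_*\le k\le 2k_*$. For every $x\in\S\setminus\cE$,
\[
\dim_H D_x(k)\ge k/k_*-1,
\]
and equality holds for almost every $x$.
\end{theorem}

\begin{rem}
One point is left open: we do not know whether $F$ and $\cE$ can be removed from Theorems \ref{thm:NWD} and \ref{thm:directions} on special surfaces. Theorem \ref{thm:cover} has no exceptions because each point of $\cE$ lies on a closed geodesic. Closed geodesics have finitely many crossings, so they belong to $\G(k^2l^2)$, as they do in \cite{Sap21}. They play no role at any other point.
\end{rem}

\subsection{Earlier results for complete geodesics}
The proof in \cite{Sap21} gives the dimension bound $1+O(k\log(1/k))$. Neither it nor, to our knowledge, later published work locates the transition.

In the other direction, Ledrappier and Lindenstrauss \cite{LL03} showed that a flow invariant measure of dimension at most 2 keeps its dimension when projected to $\S$, and that one of dimension greater than 2 has absolutely continuous projection. Applied to the measures of Lemma \ref{lem:measures}, this shows that the bound $1+k/k_*$ is attained, and that $\Im\G(k^2l^2)$ has positive area for $k>k_*$. Such projection theorems do not produce interior points or reach a prescribed point. In the critical dimension 2 the projection may even be singular \cite{HJJL12}.

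The main content of this paper is the statement about \emph{every} point. It amounts to showing that a fractal subset of $\partial\h$ meets its image under a given half-turn. This resembles the stable intersection problem for Cantor sets, which Moreira and Yoccoz \cite{MY01} solved for generic pairs. We borrow from them the plan of combining a second moment estimate with a recurrent compact set. They obtain recurrence by perturbing the Cantor sets. Here $X$ and the point are fixed, and we obtain it from measure rigidity.

\subsection{Comparison with closed geodesics}
Lenzhen and Souto \cite{LS15} studied closures of families of closed geodesics, where the transition to density occurs at linear rather than quadratic self-intersection.

The best quadratic estimates so far come from counting closed geodesics. Aougab and Souto \cite{AS18} bounded the number of curve types exponentially in the square root of the self-intersection number. Torkaman \cite{Tor26} bounded the entropy of an ergodic current by a function of its self-intersection number. Parlier \cite{Par26} proved that closed geodesics of length at most $l$ with at most $k^2l^2$ self-intersections have exponential growth rate at most $2\pi k\sqrt{|\chi|+1}$. He asked whether $\pi k\sqrt{2|\chi|}$ is the correct asymptotic as $k\to0$. The negative halves of our theorems need an entropy bound with exactly this constant, and we prove it in Lemma \ref{lem:entropy}. Like Parlier, we puncture the surface and read crossings in a trivalent graph, in the manner of Cohen and Lustig \cite{CL87}.

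\subsection{Special surfaces and surfaces with boundary}\label{sec:special}
Let $G=\mathrm{PSL}_2(\R)$, and let $\Comm(\Gamma)$ be the commensurator of $\Gamma$ in $G$, a countable group. If $\Gamma$ is not arithmetic, then $\Comm(\Gamma)$ is a cocompact lattice \cite{Mar91}. There are finitely many arithmetic surfaces of each genus \cite{Bor81}. The same holds for covers of triangle orbifolds, since the degree is at most $42|\chi|$ and bounds the cone orders. Put
\[
\Lambda=\Gamma\ \text{ if $X$ is special},\qquad \Lambda=\Comm(\Gamma)\ \text{ otherwise}.
\]
In both cases $\Lambda$ is a cocompact lattice that is not a triangle group. We let $\cE$ be the set of $x\in\S$ such that the half-turn about a lift of $x$ lies in $\Comm(\Gamma)\setminus\Lambda$.

Sapir also allows geodesic boundary, and reduces to closed surfaces by doubling. That reduction carries over the negative halves of Theorems \ref{thm:cover} and \ref{thm:NWD}, with the constant of the double. We make no claim about the threshold for surfaces with boundary.

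\subsection{Structure of the paper}
Section \ref{sec:arcs} relates the crossings of an arc to its empirical measure. It also provides a measure $\mu$ of entropy $h$ whose typical geodesics have crossing rate $(2k_*h)^2$. Section \ref{sec:entropy} shows that no measure does better.

The next three sections find, through a given point, a geodesic whose two halves are both typical for $\mu$. We follow the two halves at once, by a random walk on pairs of unit tangent vectors. In Section \ref{sec:walks} we classify the stationary measures of reversible walks of this kind. In Section \ref{sec:conductance} we build, for $h>1/2$, a reversible walk most of whose steps are typical for $\mu$ in both coordinates. In Section \ref{sec:build} we straighten its paths into geodesics. Sections \ref{sec:NWD} and \ref{sec:final} prove the theorems.

\subsection{Notation}
We use the upper half-plane with base point $o=i$, and identify $G$ with $T_1\h$ using the downward unit vector at $o$. Let $a_t(w)=e^{-t}w$ and $u_s(w)=w+s$. Let $r_\theta$ be the rotation about $o$ through the angle $\theta$, let $K$ be the group of these rotations, and let $\omega=r_\pi$. Right multiplication by $a_t$ is the geodesic flow, and right multiplication by $\omega$ is the \textbf{flip}. The geodesic tangent to $g\in G$ runs from $g(\infty)$ to $g(0)$, and $a_tu_s=u_{e^{-t}s}a_t$. Write $|g|=d(o,go)$, and for $g\notin K$ define $\theta(g)$ by $g\in r_{\theta(g)}a_{|g|}K$.

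The Lie algebra $\g$ has the norm $\|v\|^2=\operatorname{tr}(vv^T)$, and $G$ has the corresponding left invariant metric. Put
\[
N=\Lambda\backslash G,\qquad M=N\times N,
\]
and let $m_N$ be the Haar probability measure on $N$. The group $G$ acts diagonally on $M$, on the right.

For probability measures on $N$, let $\|\mu-\nu\|$ be the supremum of $\int f\,d(\mu-\nu)$ over 1-Lipschitz functions $f$. The \textbf{empirical measure} of an arc is normalized arclength on its unit tangent vectors. We write $\emp_t(p)$ for the empirical measure of $\{pa_s\mid 0\le s\le t\}$, and $\emp(p,g)=\emp_{|g|}(pr_{\theta(g)})$. The letter $C$ denotes constants that may change from line to line.

\section{Lemmas about arcs}\label{sec:arcs}

We recall some standard facts about the geodesic flow on $N$, which also hold on $T_1\S$. The entropy $h(\nu)$ is affine and upper semicontinuous on invariant probability measures. For a closed set $\mathcal C$ of probability measures we have the large deviation bound \cite{Kif90}
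\begin{equation}\label{eq:LD}
\limsup_{t\to\infty}\tfrac1t\log m_N\{p\mid \emp_t(p)\in\mathcal C\}\le\sup\{h(\nu)-1\mid \nu\in\mathcal C\text{ invariant}\}.
\end{equation}
Let $\mu$ be ergodic and $\xi>0$. By Katok's entropy formula \cite{Kat80}, if $\delta$ is small and $t$ is large, then any set of $\mu$-measure at least $1/2$ contains $e^{(h(\mu)-\xi)t}$ points that are $(t,\delta)$-separated. A Bowen ball of length $t$ and fixed small radius has Haar measure comparable to $e^{-t}$.

Suppose two rays in $\h$ have the same endpoint and start a bounded distance apart. After a bounded shift of time they converge exponentially. So over any time interval of length $l$, their empirical measures differ by $O(1/l)$. We use this without further comment.

Fix $\tau>0$ smaller than the injectivity radius of $\S$. For $v,w\in T_1\S$, let $\psi(v,w)=1$ if the open arcs of length $\tau$ issuing from $v$ and $w$ cross transversally, and $\psi(v,w)=0$ otherwise. For finite invariant measures on $T_1\S$, Bonahon's intersection form \cite{Bon88} is
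\[
i(\mu,\nu)=\tau^{-2}\iint\psi\,d\mu\,d\nu .
\]
A flip invariant $\mu$ is the same thing as a geodesic current, which is a $\Gamma$-invariant measure on unoriented geodesics in $\h$. Then $i(\mu,\mu)$ is the mass of the ordered crossing pairs modulo $\Gamma$.

Let $\#^*\alpha$ be the number of unordered pairs of \emph{times} at which $\alpha$ crosses itself. We have $\#\alpha\le\#^*\alpha$, with equality unless $\alpha$ runs all the way around a closed geodesic.

\begin{lem}\label{lem:measures}
For each $h\in(0,1]$ there is a flip invariant ergodic probability measure $\mu_h$ on $N$ of entropy $h$, with the following properties.
\begin{enumerate}
\item $\mu_{h'}\to\mu_h$ as $h'$ decreases to $h$.
\item If $\alpha_n$ are geodesic arcs in $\S$ of lengths $l_n\to\infty$ whose empirical measures on $N$ converge to $\mu_h$, then $\#^*\alpha_n/l_n^2\to(2k_*h)^2$.
\end{enumerate}
\end{lem}

\begin{claim}\label{cla:count}
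Let $\alpha_n$ be geodesic arcs of lengths $l_n\to\infty$ whose empirical measures on $T_1\S$ converge to $\mu$. Then $\liminf\#^*\alpha_n/l_n^2\ge\frac12i(\mu,\mu)$. If $\mu$ gives no mass to closed orbits, then $\#^*\alpha_n/l_n^2\to\frac12 i(\mu,\mu)$.
\end{claim}

\begin{proof}
Integrate $\psi$ over pairs of tangent vectors of $\alpha_n$, with respect to arclength. Each ordered crossing away from the ends contributes $\tau^2$, and only $O(l_n)$ crossings are near the ends. So the integral is $2\tau^2\#^*\alpha_n+O(l_n)$. The first assertion follows because $\psi$ is the indicator of an open set.

On the boundary of this set, either the two arcs lie on one geodesic, or they meet transversally at an endpoint of one of them. The second kind of pair is $\mu\times\mu$-null by flow invariance. The first kind is null if no orbit has positive mass. This gives the second assertion.
\end{proof}

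\begin{proof}[Proof of Lemma \ref{lem:measures}]
Let $\cL_Y$ be the Liouville current of a hyperbolic metric $Y$ on $\S$. By \cite{Bon88}, $i(\cL_Y,\cL_Y)=\pi^2|\chi|$. Viewed as a measure on the unit tangent bundle of $X$, the current $\cL_Y$ has mass $i(\cL_X,\cL_Y)$. Both $\cL_Y$ and this mass depend continuously on $Y$, and the mass is a proper function on Teichm\"uller space.

Let $\tilde\mu_Y$ be $\cL_Y$ normalized to have mass 1. It is ergodic and gives no mass to closed orbits. The geodesic flows of $X$ and $Y$ are time changes of each other, and by Abramov's formula mass times entropy is the same for both. Hence
\[
h(\tilde\mu_Y)=\frac{\pi^2|\chi|}{i(\cL_X,\cL_Y)},\qquad
\tfrac12 i(\tilde\mu_Y,\tilde\mu_Y)=\frac{h(\tilde\mu_Y)^2}{2\pi^2|\chi|}=\big(2k_*h(\tilde\mu_Y)\big)^2 .
\]
Since $\Lambda$ is not a triangle group, there is a proper path $Y_t$, with $Y_0=X$, of metrics lifted from the orbifold $\Lambda\backslash\h$. Along it the entropy varies continuously from 1 to 0. Take the first $t$ at which it equals $h$. The measure $\tilde\mu_{Y_t}$ is the lift of a measure on $N$, which we call $\mu_h$. It has the same entropy, and (1) holds.

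In (2), any limit of the empirical measures on $T_1\S$ is invariant and projects to $\mu_h$. It is therefore at most $[\Lambda:\Gamma]\,\tilde\mu_{Y_t}$, and equals $\tilde\mu_{Y_t}$ by ergodicity. Now apply Claim \ref{cla:count}.
\end{proof}

The next lemma lets us straighten broken paths.

\begin{lem}\label{lem:straighten}
Let $\alpha'$ be a piecewise geodesic path in $\h$ of length $l$, and let $0<\xi<1/4$. Let $\alpha$ be a geodesic arc of length at least $(1-\xi)l$ whose endpoints are within $\xi l$ of the corresponding endpoints of $\alpha'$. Then for each $p\in N$, the empirical measures of $p\alpha$ and $p\alpha'$ differ by at most $C\sqrt\xi$, where $C$ depends only on $N$.
\end{lem}

\begin{proof}
Extend $\alpha$ to a line, and let $y(t)$ be the arclength coordinate of the projection of $\alpha'(t)$ to it. Then $\dot y=\cos\phi/\cosh d$. Here $d$ is the distance to the line, and $\phi$ is the angle between $\alpha'$ and the curve equidistant from the line. If $\dot y\ge1/2$, both $d$ and $|\phi|$ are $O(\sqrt{1-\dot y})$. So for a 1-Lipschitz function $f$ on $N$ that vanishes somewhere,
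\[
\big|f(p\dot\alpha'(t))-f(p\dot\alpha(y(t)))\,\dot y(t)\big|\le C\sqrt{1-\dot y(t)}
\]
for all $t$. We have $\int_0^l(1-\dot y)\le3\xi l$, so by Cauchy--Schwarz the right side has integral at most $Cl\sqrt\xi$. The second term on the left integrates to the integral of $f$ along $p\alpha$, up to $O(\xi l)$.
\end{proof}

\section{Bounding the entropy}\label{sec:entropy}

\begin{lem}\label{lem:entropy}
Every invariant probability measure $\nu$ on $T_1\S$ satisfies
\[
h(\nu)^2\le\pi^2|\chi|\,i(\nu,\nu).
\]
If $\nu$ is ergodic, has positive entropy and attains equality, then it has full support.
\end{lem}

The proof uses the increasing function
\[
\Phi(x)=-\int_0^x\log(1-e^{-t})\,dt .
\]
It tends to $\pi^2/6$ at infinity, and $\Phi(x)=-x\log x+x+O(x^2)$ near 0.

\begin{claim}\label{cla:table}
For $a,b,c,d\ge0$,
\begin{multline*}
\Phi(a)+\Phi(b)+\Phi(c)+\Phi(d)+\Phi(a+b+c+d)\\
-\Phi(a+b)-\Phi(c+d)-\Phi(a+c)-\Phi(b+d)\le bc .
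\end{multline*}
\end{claim}

\begin{proof}
For $0<q<1$ put $(q)_n=\prod_{j=1}^n(1-q^j)$ and $\binom nj_q=(q)_n/((q)_j(q)_{n-j})$. Keeping one term of the $q$-Vandermonde identity \cite[Ch.~3]{And76} gives, for nonnegative integers,
\[
q^{b'c'}\binom{a'+b'}{a'}_q\binom{c'+d'}{c'}_q\le\binom{a'+b'+c'+d'}{a'+c'}_q .
\]
Take $q=e^{-\epsilon}$, $a'=\lfloor a/\epsilon\rfloor$, and so on. Apply $\epsilon\log$ to both sides and let $\epsilon\to0$. The claim follows because $-\epsilon\log(q)_n\to\Phi(x)$ when $\epsilon n\to x$.
\end{proof}

For a finite invariant measure $\mu$, let $\hat h(\mu)$ be its mass times the entropy of its normalization. This is additive in $\mu$.

\begin{claim}\label{cla:puncture}
$\hat h(\mu)\le\frac12i(\mu,\mu)+\frac{\pi^2}{2}(|\chi|+1)$.
\end{claim}

\begin{proof}
Averaging with the flip changes neither side. Removing the mass on closed orbits does not change $\hat h$ and does not increase $i$. So let $\mu$ be a current without atoms. Then the geodesics through any given point of $\h$ have mass zero. Otherwise, by recurrence, almost all of them would pass through a second point of its $\Gamma$-orbit, and only countably many geodesics do so.

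Take a geodesic triangulation of $\S$ with one vertex, for instance by subdividing a Delaunay decomposition. It has $2(|\chi|+1)$ triangles. Almost every geodesic traces a non-backtracking path in the dual trivalent graph, and this path determines it. A \textbf{word} of length $n$ is a non-backtracking path with $n$ edges, taken up to reversal. No such path equals its reverse. Let $\mu(w)$ be the mass of the geodesics in $\h$ that follow a fixed lift of the word $w$, and put
\[
S_n=\sum_{|w|=n}\Phi(\mu(w)).
\]
The sum $\sum_{|w|=n}\mu(w)$ does not depend on $n$. Since $\mu$ has no atoms, $\max_{|w|=n}\mu(w)\to0$. So the expansion of $\Phi$ at 0, together with Abramov's formula for the return map to the edges of the triangulation, gives
\[
\hat h(\mu)=\lim_{n\to\infty}(S_{n+1}-S_n).
\]

Orient a word $w$ of length $n\ge1$. A lift of $w$ is a strip of $n+1$ triangles. A geodesic following it enters the first triangle through its left or right free side, and leaves the last one through its left or right free side. Let $a_w,b_w,c_w,d_w$ be the masses of the types left--left, left--right, right--left and right--right. Each word of length $n+1$ extends two words of length $n$ by one edge. So summing Claim \ref{cla:table} over $w$ gives
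\[
S_{n+2}-2S_{n+1}+S_n\le\sum_{|w|=n}b_wc_w .
\]
A left--right geodesic and a right--left geodesic cross inside the strip. The pair determines the strip, as the maximal run of common triangles containing the crossing point. Hence the sum of $b_wc_w$ over all words of all lengths is at most $\frac12i(\mu,\mu)$, and
\[
\hat h(\mu)\le S_2-S_1+\tfrac12i(\mu,\mu).
\]

Words of length 2 are corners of triangles. A triangle whose corners have masses $x,y,z$ contributes to $S_2-S_1$ the amount
\[
\Phi(x)+\Phi(y)+\Phi(z)-\tfrac12\big(\Phi(x+y)+\Phi(y+z)+\Phi(z+x)\big).
\]
This is at most $\frac12(\Phi(x)+\Phi(y)+\Phi(z))\le\pi^2/4$. Summing over the triangles proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Lifting $\mu$ to a connected cover of degree $d$ multiplies $\hat h$, $i$ and $\chi$ by $d$. Apply Claim \ref{cla:puncture} in the cover, divide by $d$ and let $d\to\infty$. We get
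\begin{equation}\label{eq:free}
\hat h(\mu)\le\tfrac12i(\mu,\mu)+\tfrac{\pi^2}2|\chi| .
\end{equation}
Taking $\mu=t\nu$ and optimizing over $t$ gives the inequality.

Now let $\nu$ be as in the second assertion. Then $\mu=t\nu$, with $t=h(\nu)/i(\nu,\nu)$, attains equality in \eqref{eq:free}. Apply \eqref{eq:free} to $\mu+\epsilon\nu'$ and let $\epsilon\to0$. This gives $h(\nu')\le i(\mu,\nu')$ for every invariant probability measure $\nu'$, and equality holds for $\nu'=\nu$. So $\nu$ is an equilibrium state for $-\varphi$, where $\varphi(v)=\tau^{-2}\int\psi(v,w)\,d\mu(w)$.

The function $\varphi$ is continuous, because the geodesics through any point have mass zero. Its integral along an arc is, up to a bounded error, the mass of the geodesics separating the endpoints of a lift of the arc. That mass changes by a bounded amount when the endpoints move by at most 1. So $\varphi$ has the Bowen property. For an expansive flow with specification, such a potential has a unique equilibrium state, which is a Gibbs measure and so has full support \cite{Fra77}.
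\end{proof}

\section{Reversible walks on pairs of vectors}\label{sec:walks}

Fix $0<\epsilon<1/100$, and let $T$ be large in terms of $\epsilon$. Let $B=\{g\in G\mid T\le|g|\le T+1\}$, and let $\lambda$ be normalized Haar measure on $B$. It is invariant under inversion and under $K$ on both sides. Call a function $c$ on $M\times B$ \textbf{symmetric} if $c(zg,g^{-1})=c(z,g)$.

A \textbf{conductance} is a positive continuous symmetric function $c$. Put
\[
\deg(z)=\int c(z,g)\,d\lambda(g),\qquad \kappa(z,g)=c(z,g)/\deg(z).
\]
The associated walk moves from $z$ to $zg$, where $g$ has law $\kappa(z,\cdot)\lambda$. We write $g_1,g_2,\dots$ for its steps, $\bar g_n=g_1\cdots g_n$, and $z_n=z\bar g_n$. Probability and expectation for the walk started at $z$ are $\PP_z$ and $\E_z$. If $m$ is a $G$-invariant measure on $M$, then $\deg\cdot\,m$ is stationary, by symmetry.

Throughout this section we assume that
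\begin{equation}\label{eq:spread}
\PP_z(\theta(g_1)\in I)\le2\epsilon\quad\text{for all $z\in M$ and all arcs $I$ of length at most } e^{-\epsilon T}.
\end{equation}
Constants may depend on the walk, but not on $z$ or $n$.

\begin{lem}\label{lem:stiff}
Every stationary probability measure has the form $\deg\cdot\,m$, where $m$ is $G$-invariant.
\end{lem}

For walks with independent steps, statements of this kind are due to Benoist and Quint \cite{BQ11}. Our steps depend on the position, so we give a direct proof. It uses the familiar principle that vanishing Furstenberg entropy forces invariance (see \cite{BRH26}). Bounding the entropy in anisotropic boxes by submodularity is an idea that appears in the work of B\'enard and He \cite{BH24}.

\subsection{Expansion}
Let $v_+,v_0,v_-$ be the orthonormal basis of $\g$ on which $\Ad(a_t)^{-1}$ has eigenvalues $e^t,1,e^{-t}$. Put $v_*^\theta=\Ad(r_\theta)v_*$. In suitable orthonormal coordinates, $v_\pm^\theta=(\cos\theta,\sin\theta,\pm1)/\sqrt2$. If $\theta=\theta(g)$, then
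\begin{equation}\label{eq:Ad}
\|\Ad(g)^{-1}v\|^2=e^{2|g|}\langle v,v_+^\theta\rangle^2+\langle v,v_0^\theta\rangle^2+e^{-2|g|}\langle v,v_-^\theta\rangle^2 .
\end{equation}

\begin{claim}\label{cla:expand}
There are $\beta>0$ and $\rho<1$ such that the following hold, uniformly in $z\in M$ and $v\in\g\setminus\{0\}$.
\begin{enumerate}
\item $\E_z\|\Ad(g_1)^{-1}v\|^{-\beta}\le\rho\|v\|^{-\beta}$.
\item With probability tending to 1 as $n\to\infty$, $\|\Ad(\bar g_n)^{-1}v\|\ge e^{(1-12\epsilon)nT}\|v\|$. On this event $|\bar g_n|\ge(1-12\epsilon)nT$.
\item The broken geodesic through $o,\bar g_1o,\bar g_2o,\dots$ meets a given line $\sigma\subset\h$ with probability at most $Ce^{-\beta d(o,\sigma)}$.
\item $\PP_z(\theta(\bar g_n)\in I)\le Ce^{-\beta\sqrt n}$ for every arc $I$ of length $2e^{-\sqrt n}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\|v\|=1$. Then $\sqrt2\langle v,v_+^\theta\rangle=A\cos(\theta-\theta_0)+A'$ with $A^2+A'^2=1$. So outside two arcs of length $e^{-\epsilon T}$, its absolute value is at least an absolute constant times $e^{-2\epsilon T}$. Also $|\log\|\Ad(g_1)^{-1}v\||\le T+1$. By \eqref{eq:spread} and \eqref{eq:Ad}, for large $T$,
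\[
\E_z\log\|\Ad(g_1)^{-1}v\|\ge(1-11\epsilon)T .
\]
Now (1) follows for small $\beta$ from $e^{-x}\le1-x+x^2$, and (2) follows from Azuma's inequality.

For (3), let $v$ be a conjugate of $v_0$ that generates the translations along $\sigma$. Then $\|\Ad(g)^{-1}v\|$ is comparable to $e^{d(go,\sigma)}$. By (1), $\|\Ad(\bar g_n)^{-1}v\|^{-\beta}$ is a positive supermartingale. If the path meets $\sigma$, some $\bar g_no$ is within $T+1$ of $\sigma$. So the maximal inequality gives (3).

For (4), the points $go$ with $\theta(g)\in I$ and $|g|\ge\sqrt n+C$ are separated from $o$ by a line at distance at least $\sqrt n-C$. Apply (3) to this line, and note that $\PP_z(|\bar g_n|\le\sqrt n+C)\le C\rho^ne^{\beta\sqrt n}$ by (1).
\end{proof}

\subsection{Stationary measures}
Choose increasing finite partitions $\cP_R$ of $M$, for $R=0,1,2,\dots$, with two properties. Their atoms have diameter $O(e^{-R})$, and each ball of radius $e^{-R}$ meets $O(1)$ atoms. Dyadic cubes in finitely many charts will do. For a probability measure $\nu$ on $M$, let $H_R(\nu)$ be the entropy of $\cP_R$, and let $\nu g$ be the translate of $\nu$ by $g$. Right multiplication by $g^{\pm1}$ is $e^{|g|}$-Lipschitz. So, uniformly in $\nu$,
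\begin{equation}\label{eq:crude}
0\le H_{R+1}(\nu)-H_R(\nu)\le C,\qquad |H_R(\nu g)-H_R(\nu)|\le C(1+|g|).
\end{equation}

\begin{claim}\label{cla:three}
Let $j\ge0$ be an integer. Let $g^1,g^2,g^3\in G\setminus K$ satisfy $j\le|g^i|\le j+1$, and suppose the directions $\theta_i=\theta(g^i)$ are pairwise at least $\delta$ apart, where $0<\delta\le1$. Then for every $\nu$ and every $R\ge2j+C$,
\[
\sum_{i=1}^3H_R(\nu g^i)\ge H_{R-j}(\nu)+H_R(\nu)+H_{R+j}(\nu)-C\log(e/\delta).
\]
\end{claim}

\begin{proof}
Let $z$ have law $\nu$, and write $H_R=H_R(\nu)$. Let $Q$ be the atom of $\cP_{R-j}$ containing $z$. Choose a point $z_Q$ in each atom, and write $z=z_Q\exp Y$ with $Y\in\g\oplus\g=\g\otimes\R^2$ of norm $O(e^{j-R})$. For a vector $y$, let $[y]_R$ be its cell in the grid of mesh $e^{-R}$. Given $Q$, the cell $[Y]_{R'}$ and the $\cP_{R'}$-atom of $z$ determine each other up to $O(1)$ choices, for every $R'$.

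Let $Y^i_+,Y^i_0\in\R^2$ be the components of $Y$ along $v_+^{\theta_i}$ and $v_0^{\theta_i}$. We have
\[
zg^i=z_Qg^i\exp(\Ad(g^i)^{-1}Y),
\]
and $\Ad(g^i)^{-1}Y$ is small because $R\ge2j+C$. So the $\cP_R$-atom of $zg^i$ determines $Q$ and, by \eqref{eq:Ad}, also $[Y^i_+]_{R+j}$ and $[Y_0^i]_R$, all up to $O(1)$ choices. By the chain rule, and since conditioning lowers entropy,
\[
H_R(\nu g^i)\ge H_{R-j}+H\big([Y_+^i]_R,[Y_0^i]_R\mid Q\big)+H\big([Y_+^i]_{R+j}\mid Q,[Y]_R\big)-C .
\]

The three vectors $v_+^{\theta_i}$ form a basis of $\g$ whose dual basis has norm $O(\delta^{-3})$. So the three components $Y_+^i$ determine $Y$ with this Lipschitz constant. Hence the last entropies sum to at least $H_{R+j}-H_R-C\log(e/\delta)$.

The vectors $v_-^{\theta_i}$ form a basis with the same property. Write $Y=\sum_i v_-^{\theta_i}\otimes y_i$. The pair $(Y_+^i,Y_0^i)$ is the projection of $Y$ along $v_-^{\theta_i}$. So it determines the two coordinates $y_{i'}$ with $i'\ne i$, with Lipschitz constant $O(\delta^{-3})$. For any three discrete random variables, the entropies of the three pairs sum to at least twice the joint entropy. Apply this to the $[y_i]_R$, conditionally on $Q$. It shows that the middle entropies sum to at least $2(H_R-H_{R-j})-C\log(e/\delta)$. Adding the estimates proves the claim.
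\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stiff}]
Let $\eta$ be stationary, and start the walk at a point $z$ with law $\eta$. Put $\mathbf g=(g_1,\dots,g_n)$. Let $\mathbb Q_n$ be the law of $(z,\mathbf g)$, and let $\mathbb Q_n^*$ be the law of the reversed path $(z_n,g_n^{-1},\dots,g_1^{-1})$. We write $\KL$ for relative entropy and $I$ for mutual information. The goal is to show that
\[
\mathsf D=\KL(\mathbb Q_1^*\,\|\,\mathbb Q_1)\in[0,\infty]
\]
is zero.

\emph{Step 1: a formula for $\mathsf D$.} Both path laws are stationary Markov chains with marginal $\eta$, so $\KL(\mathbb Q_n^*\,\|\,\mathbb Q_n)=n\mathsf D$. The density of $\mathbb Q_n$ with respect to $\eta\otimes\lambda^n$ is $\prod_i\kappa(z_{i-1},g_i)$, which is bounded above and below. Its logarithm has the same mean under $\mathbb Q_n$ and $\mathbb Q^*_n$, because $c$ is symmetric and all the $z_i$ have the same law. Hence
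\[
\KL(\mathbb Q_n^*\,\|\,\eta\otimes\lambda^n)-\KL(\mathbb Q_n\,\|\,\eta\otimes\lambda^n)=n\mathsf D .
\]
The two terms on the left are $I(z_n;\mathbf g)$ and $I(z;\mathbf g)$, each increased by the relative entropy of the law of $\mathbf g$ with respect to $\lambda^n$. So
\begin{equation}\label{eq:production}
I(z_n;\mathbf g)-I(z;\mathbf g)=n\mathsf D .
\end{equation}

\emph{Step 2: three copies of the path.} Let $J=\lfloor|\bar g_n|\rfloor$ and $\mathbf g^1=\mathbf g$. Choose $\mathbf g^2,\mathbf g^3$ so that, given $(z,J)$, the three sequences $\mathbf g^i$ are independent and identically distributed. Let $\bar g^i$ be their products and $\mathbf W=(\mathbf g^1,\mathbf g^2,\mathbf g^3)$. Let $\nu$ be the conditional law of $z$ given $\mathbf W$. Since $z$ and $z_n$ have the same law,
\[
F_R:=\E\big[H_R(\nu\bar g^1)-H_R(\nu)\big]=I(\cP_R(z);\mathbf W)-I(\cP_R(z_n);\mathbf W).
\]
As $R\to\infty$, the two terms on the right increase to $I(z;\mathbf W)$ and $I(z_n;\mathbf W)$. The first limit is finite, because the laws of $\mathbf W$ given different values of $z$ have uniformly bounded densities with respect to each other. Given $\mathbf g^1$, the points $z$ and $z_n$ determine each other. So the chain rule and \eqref{eq:production} give
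\[
\lim_{R\to\infty}F_R=I(z;\mathbf g^1)-I(z_n;\mathbf g^1)=-n\mathsf D .
\]

\emph{Step 3: a lower bound for $F_R$.} By symmetry among the three copies,
\[
3F_R=\E\sum_{i=1}^3\big[H_R(\nu\bar g^i)-H_R(\nu)\big].
\]
The variable $J$ takes $O(n)$ values. By Claim \ref{cla:expand}(4), the probability that two of the directions $\theta(\bar g^i)$ are within $e^{-\sqrt n}$ of each other is therefore at most $Cne^{-\beta\sqrt n}$. On this event the sum is at least $-Cn$, by \eqref{eq:crude}. Off this event, Claim \ref{cla:three} bounds it below, for large $R$, by
\[
H_{R-J}(\nu)-2H_R(\nu)+H_{R+J}(\nu)-C\sqrt n .
\]
The second difference telescopes in $R$. By \eqref{eq:crude}, its average over $R_0$ consecutive values of $R$ is $O(n^2/R_0)$, uniformly in $\nu$. Averaging over $R$ thus gives $-n\mathsf D\ge-C\sqrt n$. Letting $n\to\infty$, we get $\mathsf D=0$.

Put $m=\eta/\deg$. We have shown that $\mathbb Q_1=c\cdot(m\otimes\lambda)$ is invariant under $(z,g)\mapsto(zg,g^{-1})$. Since $c$ is positive and symmetric, so is $m\otimes\lambda$. Thus $mg=m$ for almost every $g\in B$. The stabilizer of $m$ is then a closed subgroup of positive measure, so it is all of $G$.
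\end{proof}

\subsection{Closed orbits}\label{sec:closed}
The $G$-orbit of $(\Lambda p,\Lambda q)$ is closed exactly when $qp^{-1}\in\Comm(\Gamma)$. So there are countably many closed orbits. One of them is the diagonal $\Delta$, which corresponds to $qp^{-1}\in\Lambda$. Let $m_1$ be the invariant probability measure on $\Delta$, and let $m_2=m_N\times m_N$. The diagonal copy of $G$ is a maximal connected subgroup of $G\times G$. So by Ratner's theorem \cite{Rat91}, an ergodic $G$-invariant probability measure on $M$ is either $m_2$ or the invariant measure on a closed orbit.

Let $Z$ be a finite union of closed orbits. For some $\tau_Z>0$, the map $(z',v)\mapsto z'\exp(0,v)$ is a diffeomorphism from $Z\times\{v\in\g\mid\|v\|<\tau_Z\}$ onto a neighborhood of $Z$. We call $v$ the \textbf{displacement} of the point from $Z$. Right multiplication by $g$ replaces $v$ by $\Ad(g)^{-1}v$, provided that this has norm less than $\tau_Z$.

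Following Eskin and Margulis \cite{EM04}, put $V_Z=\|v\|^{-\beta}$ on this neighborhood and $V_Z=\tau_Z^{-\beta}$ elsewhere. If $Z$ is empty, put $V_Z=1$. When $\|v\|<e^{-T-1}\tau_Z$, Claim \ref{cla:expand}(1) gives $\E_zV_Z(z_1)\le\rho V_Z(z)$. For all other $z$, $V_Z(z_1)$ is bounded. Hence there is a constant $C_Z$ with
\begin{equation}\label{eq:drift}
\E_zV_Z(z_n)\le\rho^nV_Z(z)+C_Z .
\end{equation}
Truncating $V_Z$ and letting $n\to\infty$ shows that $\int V_Z\,d\eta\le C_Z$ for every stationary probability measure $\eta$ with $\eta(Z)=0$.

\begin{lem}\label{lem:average}
Suppose that $\int\deg\,dm_j\ge1/2$ for $j=1,2$. Then there is a finite union $Z$ of closed orbits, not including $\Delta$, such that for every compact $\K\subset M\setminus Z$,
\[
\limsup_{n\to\infty}\ \sup_{z\in\K}\ \frac1n\sum_{i=0}^{n-1}\E_z\frac1{\deg(z_i)}\le4 .
\]
\end{lem}

\begin{proof}
Let $Z$ be the union of the closed orbits on which the mean of $\deg$ is less than $1/4$. Suppose there are infinitely many, and let $m$ be a limit of the invariant probability measures on distinct ones. Applying the bound on $\int V_{Z'}\,d\eta$ to the corresponding stationary measures shows that $m(Z')=0$ for each closed orbit $Z'$. So $m=m_2$, as also follows from \cite{MS95}. This contradicts the hypothesis, so $Z$ is a finite union.

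Now consider any limit $\eta$ of the averaged laws of $z_0,\dots,z_{n-1}$, as $n\to\infty$ and the starting point varies in $\K$. It is stationary because $\kappa$ is continuous, and $\eta(Z)=0$ by \eqref{eq:drift}. By Lemma \ref{lem:stiff}, $\eta$ is proportional to $\deg\cdot\,m$, where $m$ is a $G$-invariant probability measure with $m(Z)=0$. By ergodic decomposition, $\int\deg\,dm\ge1/4$. Hence $\int(1/\deg)\,d\eta=1/\int\deg\,dm\le4$.
\end{proof}

\section{Choosing the conductance}\label{sec:conductance}

This is where the threshold $h=1/2$ appears. A step of length $T$ has about $e^T$ possible directions. Each is typical for $\mu$ in both coordinates with probability about $e^{2(h-1)T}$.

\begin{lem}\label{lem:conductance}
Let $\mu$ be a flip invariant ergodic probability measure on $N$ of entropy $h>1/2$, and let $0<\epsilon<1/100$. For all large $T$ there is a continuous symmetric function $c_0\ge0$ on $M\times B$ with the following properties.
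\begin{enumerate}
\item If $c_0((p,q),g)>0$, then $\emp(p,g)$ and $\emp(q,g)$ are within $\epsilon$ of $\mu$.
\item $\iint c_0\,dm_j\,d\lambda\ge1/2$ for $j=1,2$.
\item $\int_{\theta(g)\in I}c_0(z,g)\,d\lambda(g)\le\epsilon^2$ for all $z$ and all arcs $I$ of length at most $e^{-\epsilon T}$.
\item $c_0\le e^{(2-2h+\epsilon)T}$.
\end{enumerate}
\end{lem}

In this section constants do not depend on $T$. Put $\xi=(2h-1)\epsilon/20$. Choose $\delta\le\epsilon/2$ so that every invariant measure within $5\delta$ of $\mu$ has entropy less than $h+\xi/2$.

For $p\in N$ and $g\in B$, consider the arc $\{pr_{\theta(g)}a_t\mid0\le t\le|g|\}$. Let $\mathrm{dev}(p,g)$ be the largest distance from $\mu$ to the empirical measure of a subarc of length at least $\xi T$. Fix a continuous function $\phi:[0,\infty)\to[0,1]$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$, and put
\[
W(p,g)=\phi(\mathrm{dev}(p,g)/\delta).
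\]
This function is continuous. Since $\mu$ is flip invariant, $W(pg,g^{-1})=W(p,g)$.

\begin{claim}\label{cla:moments}
Let $T$ be large and $g,g'\in B$.
\begin{enumerate}
\item $m_N\{p\mid W(p,g)=1\}\ge e^{(h-1-\xi)T}$.
\item Suppose $|\theta(g')-\theta(g)|\le2e^{-\epsilon T}$. Put $s=r_{\theta(g')-\theta(g)}(0)\in\R$ and $t=\min(\log(1/|s|),T)$. Then
\[
m_N\{p\mid W(p,g)W(p,g')>0\}\le Ce^{(h-1)(2T-t)+2\xi T}.
\]
\end{enumerate}
\end{claim}

\begin{proof}
Consider the set of $p$ for which every subarc of length at least $\xi T$ of $\{pa_t\mid0\le t\le T+1\}$ has empirical measure within $\delta/2$ of $\mu$. By the ergodic theorem, its $\mu$-measure tends to 1. By Katok's formula it contains the centers of $e^{(h-\xi/2)T}$ disjoint Bowen balls of length $T+1$ and of a fixed radius less than $\delta/2$. On these balls the same condition holds with $\delta$ in place of $\delta/2$. Since $m_N$ is $K$-invariant, this gives (1).

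For (2), let $\Xi_l\subset\partial\h$ be the set of endpoints of the rays from $o$ whose initial arc of length $l$ has empirical measure within $4\delta$ of $\mu$. Compare these rays with the rays that have the same endpoints and start near $o$. By \eqref{eq:LD}, we see that the visual measure of $\Xi_l$ is at most $Ce^{(h-1+\xi)l}$.

The point $pr_{\theta(g)}a_t$ has law $m_N$. Let $\tilde p\in G$ be its lift to a fixed bounded fundamental domain. Suppose $W(p,g)W(p,g')>0$. Note that $t\ge\epsilon T-C\ge\xi T$. Following the first arc backwards from time $t$ shows that $\tilde p(\infty)\in\Xi_t$. If $T-t<\xi T$, this alone gives the stated bound.

Otherwise $|s|=e^{-t}$. Following the first arc forwards shows that $\tilde p(0)\in\Xi_{T-t}$. The corresponding lift of the second arc is within a bounded distance of $\tilde po$ at time $t$, and it points towards $\tilde pa_{-t}(s)=\tilde p(\pm1)$. So $\tilde p(\pm1)\in\Xi_{T-t}$ as well. The map
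\[
\tilde p\mapsto(\tilde p(\infty),\tilde p(0),\tilde p(\pm1))
\]
is a diffeomorphism from $G$ onto an open subset of $(\partial\h)^3$. It sends Haar measure on a bounded set to a measure with bounded density. So the three conditions hold with probability at most $Ce^{(h-1+\xi)(t+2(T-t))}$, which proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conductance}]
For $z=(p,q)$, put $w(z,g)=W(p,g)W(q,g)$ and
\[
\Theta(z,g)=\int_{|\theta(g')-\theta(g)|\le2e^{-\epsilon T}}w(z,g')\,d\lambda(g').
\]
Both functions are continuous, and $w$ is symmetric. For $j=1,2$, Claim \ref{cla:moments}(1) gives
\[
A_j:=\iint w\,dm_j\,d\lambda\ge e^{j(h-1-\xi)T}.
\]
For fixed $g$, the $g'$ whose parameter $t$ in Claim \ref{cla:moments}(2) lies in $[n,n+1)$ have $\lambda$-measure $O(e^{-n})$. Since $1+j(h-1)\ge2h-1$, we get
\[
\iint w\,\Theta\,dm_j\,d\lambda\le C\sum_{n\ge\epsilon T-C}e^{-n}\,e^{j(h-1)(2T-n)+2j\xi T}\le CA_j^2\,e^{8\xi T-(2h-1)\epsilon T}.
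\]
By the choice of $\xi$, this is $o(A_j^2)$ as $T\to\infty$.

We now discard the steps that lie in a crowded sector at either end. Put
\[
c_j(z,g)=\frac{w(z,g)}{A_j}\ \phi\Big(\frac{4\Theta(z,g)}{\epsilon^2A_j}\Big)\ \phi\Big(\frac{4\Theta(zg,g^{-1})}{\epsilon^2A_j}\Big),\qquad c_0=c_1+c_2 .
\]
These functions are continuous and symmetric, and (1) and (4) hold. The probability measure $A_j^{-1}w\cdot(m_j\otimes\lambda)$ is invariant under $(z,g)\mapsto(zg,g^{-1})$. By Markov's inequality, both cutoff factors equal 1 with probability $1-o(1)$ for this measure. This gives (2).

Finally, let $I$ be as in (3). If $c_j(z,g)>0$ for some $g$ with $\theta(g)\in I$, then the integral of $c_j(z,\cdot)$ over the directions in $I$ is at most $\Theta(z,g)/A_j\le\epsilon^2/2$. This gives (3).
\end{proof}

\section{Building geodesics}\label{sec:build}

We first turn long paths of the walk into geodesic blocks that end in a fixed compact set.

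\begin{lem}\label{lem:blocks}
Let $\mu$ be a flip invariant ergodic probability measure on $N$ of entropy $h>1/2$, and let $0<\delta<2h-1$. There are a finite union $Z$ of closed orbits, not including $\Delta$, and a compact set $\K^*\subset M\setminus Z$, with the following property.

For each compact $\K\subset M\setminus Z$ there is a number $L_0$ such that, for every $z=(p,q)\in\K$ and $v\in\g\setminus\{0\}$, there are $\ell\in[1/\delta,L_0]$ and a $3e^{-\ell}$-separated set $\Sigma\subset[0,1]$ with at least $e^{(2h-1-\delta)\ell}$ elements, all of whose points $s$ satisfy:
\begin{enumerate}
\item $\emp_\ell(pu_s)$ and $\emp_\ell(qu_s)$ are within $\delta$ of $\mu$;
\item $zu_sa_\ell\in\K^*$;
\item $\|\Ad(u_sa_\ell)^{-1}v\|\ge2\|v\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\epsilon$ small in terms of $\delta$, and then $T$ large. Let $c=c_0+\epsilon$, where $c_0$ is given by Lemma \ref{lem:conductance}. This is a conductance with $\deg\ge\epsilon$. It satisfies \eqref{eq:spread} and the hypothesis of Lemma \ref{lem:average}, and
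\begin{equation}\label{eq:density}
\kappa\le e^{(2-2h+2\epsilon)T}.
\end{equation}
Call a step \textbf{bad} if $c_0$ vanishes on it. A step from $z'$ is bad with probability at most $\epsilon/\deg(z')$. Let $Z$ be given by Lemma \ref{lem:average}, and put
\[
\K^*=\{z'ra_{-t}\mid V_Z(z')\le10(C_Z+1),\ r\in K,\ 0\le t\le1\}.
\]
This set is compact and misses $Z$.

Let $\sigma$ be the line from 0 to 1, and let $g_0=u_{1/2}a_{t_0}$. The point $g_0o$ lies below $\sigma$, at distance $t_0-\log2$. Start the walk at $zg_0$, which ranges over a compact subset of $M\setminus Z$. Choose $t_0$ large, and then $n$ large in terms of $\K$. Each of the following events then has probability at least $9/10$.
\begin{itemize}
\item The point $g_0\bar g_no$ lies below $\sigma$ (Claim \ref{cla:expand}(3)).
\item The map $\Ad(\bar g_n)^{-1}$ expands $\Ad(g_0)^{-1}v$ by a factor of at least $e^{(1-12\epsilon)nT}$, so that $|\bar g_n|\ge(1-12\epsilon)nT$ (Claim \ref{cla:expand}(2)).
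\item At most $50\epsilon n$ of the first $n$ steps are bad (Lemma \ref{lem:average} and Markov's inequality).
\item $V_Z(z_n)\le10(C_Z+1)$ (by \eqref{eq:drift}).
\end{itemize}
So all four hold with probability at least $1/2$. Assume that they do.

Write $g_0\bar g_n=u_sa_tr$ with $r\in K$, and put $\ell=\lfloor t\rfloor$. Then $0<s<1$ and $\ell=|\bar g_n|+O(t_0)$. Properties (2) and (3) hold for large $n$. The broken path through the points $g_0\bar g_io$ has length between $nT$ and $n(T+1)$. Its translates by $p$ and by $q$ have empirical measures within $C\epsilon$ of $\mu$, by Lemma \ref{lem:conductance}(1) and the bound on bad steps. Its endpoints are within $O(t_0)$ of those of the geodesic arc from $u_so$ to $u_sa_\ell o$. So Lemma \ref{lem:straighten} gives (1), with error $C\sqrt\epsilon\le\delta$.

It remains to count. By \eqref{eq:density}, the law of $\bar g_n$ is at most $e^{(2-2h+2\epsilon)nT}\lambda^{*n}$. The measure $\lambda^{*n}$ is rotation invariant. So it gives mass $O(e^{-d})$ to the set of $g$ for which $go$ lies in a given ball of bounded radius at distance $d$ from $o$. For fixed $\ell$, confining $s$ to an interval of length $6e^{-\ell}$ confines $\bar g_no$ to such a ball. On our event, this therefore has probability at most $Ce^{-(2h-1-14\epsilon)nT}$.

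Some value of $\ell$ occurs on our event with probability at least $1/(Cn)$. Let $\Sigma$ be a maximal $3e^{-\ell}$-separated set among the values of $s$ that occur with it. Then $\Sigma$ has at least $e^{(2h-1-14\epsilon)nT}/(Cn)$ elements. Since $\ell\le n(T+1)+O(t_0)$, this exceeds $e^{(2h-1-\delta)\ell}$ for large $n$.
\end{proof}

We call the pairs $(s,\ell)$ with $s\in\Sigma$ \textbf{blocks} at $z$. They concatenate as follows. Suppose that $(s_n,\ell_n)$ is a block at $z^{(n-1)}$ for each $n\ge1$, where $z^{(0)}=z$ and $z^{(n)}=z^{(n-1)}u_{s_n}a_{\ell_n}$. Put
\begin{equation}\label{eq:concat}
t_n=\ell_1+\dots+\ell_n,\qquad s=\sum_{n\ge1}s_ne^{-t_{n-1}}\in[0,2].
\end{equation}
For $0\le t\le\ell_n$ we have $zu_sa_{t_{n-1}+t}=z^{(n-1)}u_{s_n}a_tu_{s'}$ with $0\le s'\le2e^{t-\ell_n}$. So during $[t_{n-1},t_n]$, each coordinate of the orbit of $zu_s$ has empirical measure within $O(1/\ell_n)$ of that of the $n$th block. It is therefore within $O(\delta)$ of $\mu$.

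\begin{lem}\label{lem:generic}
Let $1/2\le h\le1$, and suppose $z=(p,q)\in M$ lies on no closed orbit other than $\Delta$. Then the set of $s\in[0,2]$ such that $\emp_t(pu_s)\to\mu_h$ and $\emp_t(qu_s)\to\mu_h$ as $t\to\infty$ is nonempty, and has Hausdorff dimension at least $2h-1$.
\end{lem}

\begin{proof}
Choose $h_j>1/2$ with $h_j\to h$ and $\mu_{h_j}\to\mu_h$. If $h>1/2$, take $h_j=h$. Choose $\delta_j\to0$ with $0<\delta_j<2h_j-1$. Let $Z_j$ and $\K_j^*$ be given by Lemma \ref{lem:blocks} for $\mu_{h_j}$ and $\delta_j$. The $G$-orbit of $z$ misses every $Z_j$.

Define compact sets $\K_j\subset M\setminus Z_j$ inductively, starting from $\K_1=\K_1^*\cup\{z\}$. Let $L_j$ be the bound on block lengths for $\K_j$. Let $U_j$ be the open set of points whose displacement from $Z_{j+1}$ has norm less than $e^{-L_j-2}\tau_{Z_{j+1}}$. It is empty if $Z_{j+1}$ is. Put $\K_{j+1}=\K^*_{j+1}\cup(M\setminus U_j)$.

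We build a tree. Each node has a level $j$, a state in $\K_j$, and a time. The root has level 1, state $z$ and time 0. The children of a node of level $j$, state $z'$ and time $t$ correspond to the blocks $(s,\ell)$ at $z'$ for $\mu_{h_j}$ and $\delta_j$. To obtain these blocks, we take $v$ to be the displacement of $z'$ from $Z_{j+1}$ if $z'\in U_j$, and any nonzero vector otherwise. A child has state $z'u_sa_\ell$ and time $t+\ell$. It has level $j+1$ if its time is at least $jL_{j+1}$ and its state is outside $U_j$. Otherwise it has level $j$.

While a branch stays at level $j$ inside $U_j$, its displacement is nonzero and at least doubles at each step. So it must leave $U_j$, and every branch passes through all levels. A block of level $j$ has length at most $L_j$ and starts at time at least $(j-1)L_j$. Hence $\ell_{n+1}/t_n\to0$ along every branch. It follows that the number $s$ given by \eqref{eq:concat} satisfies both limits in the statement.

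Split a unit mass equally among the children at each node. This defines a measure on the set of these $s$. A node at time $t_n$ corresponds to an interval of length $2e^{-t_n}$. These intervals are nested, and each is at distance at least $e^{-t_n}$ from those of its siblings. So if $e^{-t_{n+1}}\le r<e^{-t_n}$, the interval of radius $r$ about $s$ has mass at most that of the $n$th node of its branch. This mass is at most $e^{-(2h-1-o(1))t_n}$. Since $t_{n+1}/t_n\to1$, the lower local dimension is at least $2h-1$ at every point of the set, and the lemma follows.
\end{proof}

To apply these lemmas at a point $x\in\S$, choose $\tilde p\in G$ such that $\tilde po$ is a lift of $x$. Put $p=\Lambda\tilde p$ and
\[
z_x=(p,p\omega)\in M .
\]
This point is well defined up to the action of $K$. The half-turn about $\tilde po$ is $\tilde p\omega\tilde p^{-1}$. So $z_x$ lies on a closed orbit other than $\Delta$ exactly when $x\in\cE$.

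For $s\in[0,2]$, define $\theta$ by $r_\theta(0)=s$. Let $\gamma^{x,s}$ be the geodesic through $x$ tangent to $\tilde pr_\theta$. Its forward half is asymptotic to the ray from $\tilde pu_s$. Since $r_\theta\omega=\omega r_\theta$, its backward half is asymptotic to the ray from $\tilde p\omega u_s$. Thus the two coordinates of $z_xu_sa_t$ track the two halves of $\gamma^{x,s}$. The map $s\mapsto\theta$ is bi-Lipschitz.

\section{Nowhere density}\label{sec:NWD}

The negative halves of the theorems use the following covering estimate. As in \cite{Sap21}, it rests on the fact that an arc of length $l$ is known to precision $e^{-l/2}$ at its midpoint.

\begin{claim}\label{cla:box}
Let $A\subset T_1\S$. Suppose that every limit of empirical measures of arcs $\{v_na_t\mid |t|\le l_n/2\}$, with $v_n\in A$ and $l_n\to\infty$, has entropy at most $h$. Then $A$ has upper box dimension at most $1+2h$.
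\end{claim}

\begin{proof}
These limits form a compact set. Given $\xi>0$, choose a closed neighborhood $\mathcal C$ of it in which every invariant measure has entropy at most $h+\xi$. If $w$ is within $e^{-l/2}$ of $v\in A$, then the arcs of length $l$ centered at $v$ and $w$ have empirical measures within $O(1/l)$ of each other. So for large $l$, the one centered at $w$ lies in $\mathcal C$. By \eqref{eq:LD}, the $e^{-l/2}$-neighborhood of $A$ has volume at most $e^{(h-1+2\xi)l}$. As $T_1\S$ has dimension 3, the upper box dimension of $A$ is at most $3-2(1-h-2\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NWD}]
For the first assertion we may take $k=k_*$. Let $\Omega\subset T_1\S$ be the set of vectors tangent to geodesics all of whose open subarcs $\alpha$ of length $l\ge L$ satisfy $\#^*\alpha\le k_*^2l^2$. It is invariant, and it is compact because transverse crossings persist under perturbation. It is not all of $T_1\S$, by Lemma \ref{lem:measures} with $h=1$.

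If $\Omega$ is nonempty, let $\nu$ be an ergodic measure of maximal entropy on it. Applying Claim \ref{cla:count} to a generic orbit gives $i(\nu,\nu)\le2k_*^2$. By Lemma \ref{lem:entropy}, $h(\nu)\le1/2$, and equality would force $\nu$ to have full support. So $h(\nu)<1/2$, and $\Omega$ has dimension less than 2 by Claim \ref{cla:box}.

Consider a convergent sequence of vectors tangent to geodesics in $\G(k_*^2l^2,L)$. If infinitely many lie on closed geodesics of bounded length, then the limit lies on a closed geodesic. Otherwise, $\#$ and $\#^*$ eventually agree on subarcs of any given length, and the limit lies in $\Omega$. So the closure of $\Im\G(k_*^2l^2,L)$ is contained in the union of the projection of $\Omega$ and countably many curves. It has dimension less than 2, and hence empty interior.

Now let $k>k_*$, and choose $h\in(1/2,1]$ with $2k_*h<k$. By Lemma \ref{lem:measures}(2), there are $\delta_0>0$ and $l_0$ with the following property. Every arc $\alpha$ of length $l\ge l_0$ whose empirical measure is within $\delta_0$ of $\mu_h$ satisfies $\#^*\alpha\le k^2l^2$. Apply Lemma \ref{lem:blocks} to $\mu_h$ with $\delta$ much smaller than $\delta_0$, and put
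\[
F=\{x\in\S\mid z_x\in Z\}.
\]
Then $F\subset\cE$, so $F$ is empty if $X$ is not special. For $x\in F$, the half-turn about a lift of $x$ lies in one of finitely many double cosets $\Lambda g\Lambda$ with $g\in\Comm(\Gamma)$. Each of these is a finite union of cosets of $\Lambda$, so it meets every compact subset of $G$ in a finite set. Hence $F$ is finite.

Let $A\subset\S\setminus F$ be compact. Take $\K$ to be the union of $\K^*$ and all the points $z_x$ with $x\in A$. From any such $z_x$ we can concatenate blocks forever, and all of them have length at most $L_0$. Let $s$ be given by \eqref{eq:concat}. Since $\mu_h$ is flip invariant, every subarc of $\gamma^{x,s}$ of length $l$ has empirical measure within $O(\delta)+O(L_0/l)$ of $\mu_h$. So $\gamma^{x,s}\in\G(k^2l^2,L)$ for all large $L$, uniformly in $x\in A$.
\end{proof}

\section{Covering the surface, and Hausdorff dimension}\label{sec:final}

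\begin{proof}[Proof of Theorems \ref{thm:cover} and \ref{thm:directions}]
We begin with the upper bounds. Let $D(k)\subset T_1\S$ be the set of all vectors tangent to geodesics in $\G(k^2l^2)$, and fix $k'>k$. Let $A_n$ be the set of $v$ such that, for all $l\ge n$, the arc $\alpha$ of length $l$ centered at $v$ has $\#^*\alpha\le k'^2l^2$. Apart from countably many closed orbits, $D(k)$ is contained in $\bigcup_nA_n$.

By Claim \ref{cla:count}, each limit $\nu$ of empirical measures of long arcs centered in $A_n$ has $i(\nu,\nu)\le2k'^2$. By Lemma \ref{lem:entropy},
\[
h(\nu)\le\pi\sqrt{2|\chi|}\,k'=\frac{k'}{2k_*}.
\]
Apply Claim \ref{cla:box} and let $k'\to k$. We get $\dim_HD(k)\le1+k/k_*$. Projecting to $\S$ gives the second assertion of Theorem \ref{thm:cover}. For $k\ge k_*$, the slicing inequality \cite[Theorem 7.7]{Mat95} gives $\dim_HD_x(k)\le k/k_*-1$ for almost every $x$.

Next, let $k_*\le k\le2k_*$ and $x\notin\cE$. Apply Lemma \ref{lem:generic} to $z_x$ with $h=k/(2k_*)$. It gives a nonempty set of $s$, of dimension at least $k/k_*-1$, for which both halves of $\gamma^{x,s}$ equidistribute for $\mu_h$. As $\mu_h$ is flip invariant, the empirical measure of $\gamma_l^{x,s}$ tends to $\mu_h$. By Lemma \ref{lem:measures}(2), $\#^*\gamma^{x,s}_l\sim k^2l^2$. This proves Theorem \ref{thm:directions}. The case $k=k_*$ shows that $\S\setminus\cE\subset\Im\G(k_*^2l^2)$.

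Finally, let $x\in\cE$, and let $\iota$ be the half-turn about a lift $\tilde x$. The group $\Gamma\cap\iota\Gamma\iota$ has finite index in $\Gamma$, so it contains some $g\ne1$. Then $\iota\cdot g\iota g^{-1}=(\iota g\iota)g^{-1}$ belongs to $\Gamma$. It is the product of the half-turns about the distinct points $\tilde x$ and $g\tilde x$, so it is a translation along the line through them. Thus $x$ lies on a closed geodesic, and $\Im\G(k_*^2l^2)=\S$. The same then holds for every $k\ge k_*$.
\end{proof}

\begin{thebibliography}{HJJL12}

\bibitem[And76]{And76} G. E. Andrews, \emph{The theory of partitions}, Addison-Wesley, 1976.

\bibitem[AS18]{AS18} T. Aougab and J. Souto, \emph{Counting curve types}, Amer. J. Math. 140 (2018).

\bibitem[BH24]{BH24} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

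\bibitem[BQ11]{BQ11} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BS85]{BS85} J. S. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).

\bibitem[Bon88]{Bon88} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[Bor81]{Bor81} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).

\bibitem[BRH26]{BRH26} A. Brown and F. Rodriguez Hertz, \emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures}, arXiv:2611.41798.

\bibitem[CL87]{CL87} M. Cohen and M. Lustig, \emph{Paths of geodesics and geometric intersection numbers I}, in Combinatorial group theory and topology, Ann. of Math. Stud. 111, 1987.

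\bibitem[EM04]{EM04} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem[Fra77]{Fra77} E. Franco, \emph{Flows with unique equilibrium states}, Amer. J. Math. 99 (1977).

\bibitem[HJJL12]{HJJL12} R. Hovila, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and F. Ledrappier, \emph{Singularity of projections of 2-dimensional measures invariant under the geodesic flow}, Comm. Math. Phys. 312 (2012).

\bibitem[Kat80]{Kat80} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[Kif90]{Kif90} Y. Kifer, \emph{Large deviations in dynamical systems and stochastic processes}, Trans. Amer. Math. Soc. 321 (1990).

\bibitem[Lal14]{Lal14} S. P. Lalley, \emph{Statistical regularities of self-intersection counts for geodesics on negatively curved surfaces}, Duke Math. J. 163 (2014).

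\bibitem[LL03]{LL03} F. Ledrappier and E. Lindenstrauss, \emph{On the projections of measures invariant under the geodesic flow}, Int. Math. Res. Not. (2003).

\bibitem[LS15]{LS15} A. Lenzhen and J. Souto, \emph{Variations on a theorem of Birman and Series}, arXiv:1512.04360.

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[MY01]{MY01} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem[MS95]{MS95} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Par26]{Par26} H. Parlier, \emph{Counting curves with bounded intersection}, arXiv:2610.32723.

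\bibitem[Rat91]{Rat91} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Sap21]{Sap21} J. Sapir, \emph{A Birman--Series type result for geodesics with infinitely many self-intersections}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1609.00428.

\bibitem[Tor26]{Tor26} T. Torkaman, \emph{Entropy and self-intersection number of geodesic currents on compact hyperbolic surfaces}, arXiv:2604.05174.

\end{thebibliography}

\end{document}
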